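\documentclass[12pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Ee}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

{\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
}
{\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newtheorem{example}[theorem]{Example}
}

\begin{document}

\title{Polynomial values modulo squares}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $P(x)$ be an integer polynomial of even degree $d\ge 4$ without multiple roots.
We prove that $P(m)P(n)$ is a non-zero square for only $O(N^{1-1/(50d^2)})$ pairs of distinct
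integers $m,n\in[1,N]$. Hence almost all the fields $\Qq(\sqrt{P(n)})$ are distinct, as conjectured by
Cutter, Granville and Tucker. We deduce the central limit theorem predicted by Chinis and Shala
for a random completely multiplicative sign along the values of $P$.
Both results are unconditional and put no restriction on the irreducible factors of $P$.
The case of odd degree remains open.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Let $P\in\Zz[x]$ be a polynomial of degree $d\ge 2$ without multiple roots, and let $F(N)$ be the number of
distinct fields among $\Qq(\sqrt{P(1)}),\ldots,\Qq(\sqrt{P(N)})$.
The following was proved in \cite{CGT} and in \cite[Theorem 3.5]{Po}:

\begin{theorem*}[Cutter--Granville--Tucker, Poonen]
If $d\le 3$, or if the $abc$ conjecture holds, then $F(N)=N+o(N)$.
\end{theorem*}

The conclusion is conjectured in \cite{CGT} for every such $P$. We begin by proving it, with a power
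saving, in all even degrees. For a square-free integer $\kappa\ge1$ let $R_\kappa(N)$ be the number of pairs of
integers $m\neq n$ in $[1,N]$ such that
$$P(m)P(n)=\kappa z^2\quad\text{for some integer } z\ge 1.$$

\begin{theorem}
\label{th:pairs}
Let $P\in\Zz[x]$ have even degree $d\ge4$ and no multiple root. Set $\eta=\frac1{50d^2}$.
Then $R_\kappa(N)=O(N^{1-\eta})$, where the constant depends on $P$ but not on $\kappa$. In particular
$$F(N)=N+O(N^{1-\eta}).$$
\end{theorem}

The second statement is the case $\kappa=1$, since two non-zero integers define the same field exactly when
their product is a square.

The earlier proofs of $F(N)\sim N$ start by showing that $P(n)$ seldom has a large square divisor.
De la Bret\`eche, Wang and Xu \cite{BWX} carry this out, with a power saving, when all the irreducible factors
of $P$ have degree at most $3$. The preprint \cite{OA} obtains the density of square-free values of
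irreducible quartics; we know of no such result for an irreducible polynomial of larger degree.
For an arbitrary $P$, the work of Dvornicich and Zannier \cite{DZ} gives $F(N)\gg N/\log N$,
and Bilu and Luca \cite{BL} improved this to $N/(\log N)^{1-c}$ for a small $c>0$.

For example Theorem \ref{th:pairs} applies to $x^6+2$ and to $x^{100}+2$, and it needs no information on
their square-free values. The analogous statement in degree one is false:
for $P(x)=x$ we have $F(N)\sim 6N/\pi^2$.

\bigskip

Our second result concerns random multiplicative functions. Let $g(p)$, for $p$ prime, be independent random variables
equal to $1$ or $-1$ with probability $\frac12$. Extend $g$ to the positive integers by complete multiplicativity,
and set $g(u)=0$ for $u\le0$. This \emph{extended Rademacher function} is the usual model for the Liouville
function and for quadratic characters. Suppose that the leading coefficient of $P$ is positive and let
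$$S_N=\sum_{1\le n\le N} g(P(n)).$$
Chinis and Shala \cite[\S1.4]{CS} predicted that $S_N$ is asymptotically Gaussian. When the $g(p)$ are uniform on
the unit circle the corresponding problem was solved by Klurman, Shkredov and Xu \cite{KSX}. For signs, the best result
is \cite[Theorem 1.2]{BWX}:

\begin{theorem*}[de la Bret\`eche--Wang--Xu]
If every irreducible factor of $P$ has degree at most $3$, then $S_N/\sqrt N$ converges in law to the
standard Gaussian.
\end{theorem*}

For factors of larger degree their proof depends on a power-saving form of the square-free sieve conjecture.
In even degree we remove this hypothesis.

\begin{theorem}
\label{th:clt}
Let $P\in\Zz[x]$ have even degree $d\ge4$, no multiple root and a positive leading coefficient.
Then $S_N/\sqrt N$ converges in law to the standard Gaussian as $N\to\infty$.
\end{theorem}

Together with the known case $d=2$, this settles both conjectures for all polynomials of even degree.
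It falls short of the full conjectures: we prove nothing new for odd $d$.

\bigskip

We count integral points on the surface $z^2=\kappa P(x)P(y)$ by the determinant method of
Bombieri--Pila \cite{BP} and Heath-Brown \cite{Hb}, using many primes at once as Salberger \cite{Sa} does.
As $d$ is even, the curve $y^2=P(x)$ has two places at infinity and $z$ is a Laurent series in $1/x$ and $1/y$.
This makes the determinant small. Expansions at infinity go back to Runge, and Corvaja and Zannier \cite{CZ}
used them to count integral points on curves. These two ingredients lead to $N^{1+\epsilon}$, which just fails.
The saving comes from the fact that $P(m)$ and $P(n)$ have a large common divisor, so that polynomials vanishing to
high order where $P(x)=P(y)=0$ take highly divisible values. Common divisors are exploited in a similar spirit in \cite{BCZ}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
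\section{Integral points on the surface}
\label{sec:surface}

\subsection{Notation}

From now on $P$ is as in Theorem \ref{th:pairs}, $c$ is its leading coefficient, and $N$ is large.
Implied constants may depend on $P$ and on $\epsilon>0$, which is arbitrarily small and may change from line to line.
They never depend on $\kappa$.

If $P(n)\neq0$, let $q(n)$ be the square-free positive integer such that $|P(n)|/q(n)$ is a square.
Let $\cP_\kappa$ be the set of pairs counted by $R_\kappa(N)$. For $(m,n)\in\cP_\kappa$ we have
\begin{equation}
\label{eq:core}
q(m)q(n)=\kappa\cdot\gcd(q(m),q(n))^2,
\end{equation}
and $q(m)$ is determined by $q(n)$ and $\kappa$.

Let $\rho(u)$ be the number of roots of $P$ modulo $u$. For square-free $u$ we have $\rho(u)\ll d^{\omega(u)}$,
where $\omega(u)$ is the number of prime factors. So for square-free $u\le N^{O(1)}$,
\begin{equation}
\label{eq:roots}
\#\{1\le n\le N : u\mid P(n)\}\ll N^\epsilon\left(\frac Nu+1\right).
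\end{equation}

We assume $\kappa\le N^{1/2}$ until \S\ref{sec:end}.

\subsection{Siegel's theorem}

We use a uniform version of Siegel's theorem. It follows from Evertse--Silverman \cite[Theorem 1(b)]{ES};
the deduction is written out in \cite[\S3]{BWX}.

\begin{theorem}
\label{th:siegel}
There is a constant $C$, depending only on $P$, such that for every square-free $u\ge1$ there are at most
$C^{1+\omega(u)}$ integers $n$ with $q(n)=u$.
\end{theorem}

As $q(n)\ll N^d$ for $1\le n\le N$, each value of $q$ is taken $O(N^\epsilon)$ times on $[1,N]$.
In particular each $n$ belongs to $O(N^\epsilon)$ pairs of $\cP_\kappa$.

\subsection{Lines}

We recall a form of Hilbert's irreducibility theorem due to Walkowiak \cite{Wa}, see also \cite[Theorem 4.5]{De}.

\begin{theorem}
\label{th:hilbert}
Let $f\in\Zz[t,z]$ be irreducible, monic of degree $2$ in $z$, of total degree at most $D$, with coefficients
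bounded by $H$. Then $f(t,z)$ has an integral root $z$ for $O_{D,\epsilon}\big((HB)^\epsilon B^{1/2}\big)$ integers $t$ with $|t|\le B$,
where $B\ge1$.
\end{theorem}

\begin{lemma}
\label{lem:lines}
Every line contains $O(N^{1/2+\epsilon})$ points of $\cP_\kappa$.
\end{lemma}

\begin{proof}
We may suppose that the line contains two points of $\cP_\kappa$; let $(x_0,y_0)$ be one of them.
The points of $\cP_\kappa$ on the line are of the form $(x_0+\alpha t,y_0+\beta t)$ with $t\in\Zz$, $|t|\le N$,
for fixed coprime integers $\alpha,\beta$ bounded by $N$. Set
$$Q(t)=\kappa P(x_0+\alpha t)P(y_0+\beta t).$$

\textbf{First case: $Q$ is not a square in $\Qq[t]$.}
Then $z^2-Q(t)$ is irreducible, its coefficients are $N^{O(1)}$, and Theorem \ref{th:hilbert} applies.

\textbf{Second case: $Q$ is a square.}
Since $P$ has simple roots and $Q(0)\ne0$, we have $\alpha\beta\neq0$, and the two factors of $Q$ have the same roots.
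The line is therefore the graph of an affine map $\phi$, with rational slope, that permutes the roots of $P$.
A power of $\phi$ fixes two points, so $\phi$ has finite order and its slope is $\pm1$. Moreover $\phi$ fixes
the mean $\bar r$ of the roots. The line is thus $(y=x)$, which does not meet $\cP_\kappa$, or $(x+y=2\bar r)$, which has
$O(1)$ points with positive integral coordinates.
\end{proof}

\subsection{Curves of large degree}

The next bound is due to Binyamini, Cluckers and Novikov \cite[Theorem 2]{BCN}. We use it as they do in their
proof of dimension growth.

\begin{theorem}
\label{th:bcn}
There is an absolute constant $C$ such that, for $B\ge3$, an irreducible curve of degree $D$ in $\Cc^2$ has at most
$CD^2B^{1/D}(\log B)^C$ integral points in $[-B,B]^2$.
\end{theorem}

\begin{lemma}
\label{lem:curves}
A plane curve of degree $E\le N^{1/2}$, not necessarily irreducible, contains $O(EN^{1/2+\epsilon})$ points of $\cP_\kappa$.
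\end{lemma}

\begin{proof}
It suffices to prove that a component of degree $D$ contains $O(DN^{1/2+\epsilon})$ points.
For $D=1$ this is Lemma \ref{lem:lines}. For $2\le D\le\log N$ we have $D^2N^{1/D}\le DN^{1/2}\log N$,
and for $\log N<D\le N^{1/2}$ we have $D^2N^{1/D}\ll DN^{1/2}$. We conclude by Theorem \ref{th:bcn}.
\end{proof}

\subsection{The auxiliary curve}

Set
$$\lambda=\frac1{4d},\qquad \delta=\frac25\lambda^2=\frac1{40d^2}.$$
Let $\cS$ be the set of $(m,n)\in\cP_\kappa$ such that
$$m,n\ge N^{1-\delta}\quad\text{and}\quad \gcd(P(m),P(n))\ge N^{1/2}.$$
The following lemma is the heart of the paper. Its proof occupies the next three subsections.

\begin{lemma}
\label{lem:aux}
The set $\cS$ lies on a plane curve of degree $O(N^{1/2-\delta})$.
\end{lemma}

Let $M=\lfloor N^{1/2-\delta}\rfloor$ and $\mu=\lceil\lambda M\rceil$. Let $\cF$ be the family of polynomials
$$x^iy^jP(x)^aP(y)^bz^l$$
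with non-negative exponents such that
$$i,j<d,\qquad a,b<M,\qquad a+b\ge\mu,\qquad l\le1.$$
They are linearly independent, because the $x^iP(x)^a$ have distinct degrees. Their number is
$$k=2d^2\left(M^2-\frac{\mu(\mu+1)}2\right)=d^2M^2(2-\lambda^2)+O(M).$$

Choose $k$ points $(m_\nu,n_\nu)\in\cS$, and let $z_\nu\ge1$ be defined by $\kappa P(m_\nu)P(n_\nu)=z_\nu^2$.
By the definition of $\cP_\kappa$ each $z_\nu$ is an integer, and so is
$$\Delta=\det\big(f(m_\nu,n_\nu,z_\nu)\big)_{1\le\nu\le k,\ f\in\cF}.$$

For $h\ge0$ let $A(h)$ be the least value of $\sum(\alpha+\beta)$, taken over $h$ distinct pairs $(\alpha,\beta)$ of
non-negative integers. There are $s+1$ pairs with $\alpha+\beta=s$, so
$$A(h)=\tfrac{2\sqrt2}3h^{3/2}+O(h).$$
Finally set
$$\theta=\tfrac43\sqrt{1-\lambda^2/2},\qquad \Lambda=kdM\log N,$$
so that
\begin{equation}
\label{eq:theta}
\tfrac{2\sqrt2}3k^{3/2}\log N=(\theta+o(1))\Lambda.
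\end{equation}
The terms $o(1)$ are uniform in $\kappa$ and in the chosen points.

\subsection{Divisibility of the determinant}

\begin{lemma}
\label{lem:lower}
If $\Delta\neq0$ then
$$\log|\Delta|\ge\left(2\lambda^2+\theta\left(\tfrac12-\delta\right)-o(1)\right)\Lambda.$$
\end{lemma}

\begin{proof}
\textbf{Common divisors.}
Let $e_\nu=\gcd(P(m_\nu),P(n_\nu))$. As $a+b\ge\mu$, the row $\nu$ is divisible by $e_\nu^\mu$.
Divide each row by this factor, and let $\Delta'\in\Zz$ be the new determinant. Since $e_\nu\ge N^{1/2}$ and
$\lambda/(2d)=2\lambda^2$,
\begin{equation}
\label{eq:gcd}
\log|\Delta|\ge\log|\Delta'|+\tfrac12k\mu\log N\ge\log|\Delta'|+2\lambda^2\Lambda.
\end{equation}

\textbf{One prime.}
Let $w_\nu=2c\kappa\operatorname{disc}(P)P(m_\nu)P(n_\nu)$, a non-zero integer of size $N^{O(1)}$.
Fix a prime $p$. Call the row $\nu$ \emph{good} if $p\nmid w_\nu$, and let $k_p$ be the number of good rows.
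Suppose for the moment that $k_p>0$. For a good row, $e_\nu$ and $z_\nu$ are units of $\Zz_p$.

Sort the good rows into classes according to $(m_\nu,n_\nu,z_\nu)$ modulo $p$. The polynomial $P$ has simple roots
modulo $p$ and $p$ is odd. If $\chi$ is the Legendre symbol, Weil's bound shows that the number of classes is at most
$$\sum_{x,y\bmod p}\big(1+\chi(\kappa P(x)P(y))\big)\le p^2+\Big|\sum_{x\bmod p}\chi(P(x))\Big|^2\le p^2+d^2p.$$

Take a class with $h$ rows, and let $(m_0,n_0,z_0)$ be one of its points. At the points of the class
$$z=z_0\left(\frac{P(x)P(y)}{P(m_0)P(n_0)}\right)^{1/2},$$
where the square root is the power series in $x-m_0$ and $y-n_0$ with constant term $1$. Its coefficients lie in $\Zz_p$.
Hence on this class every $f\in\cF$ is given by a power series over $\Zz_p$ in $x-m_0$ and $y-n_0$, and these two
quantities are divisible by $p$. By the Cauchy--Binet formula, any $h\times h$ minor taken in the $h$ rows is
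a $\Zz_p$-linear combination of determinants $\det\big((m_\nu-m_0)^\alpha(n_\nu-n_0)^\beta\big)$, each involving $h$ distinct pairs
$(\alpha,\beta)$. So the minor is divisible by $p^{A(h)}$.

Let $h_1,h_2,\ldots$ be the sizes of the classes. Laplace expansion and H\"older's inequality give
$$v_p(\Delta')\ge\sum_iA(h_i)\ge\frac{2\sqrt2}3\cdot\frac{k_p^{3/2}}{\sqrt{p^2+d^2p}}-O(k).$$
The resulting bound also holds if $k_p=0$. As $k_p^{3/2}\ge k^{3/2}-\frac32k^{1/2}(k-k_p)$, we obtain for every prime $p$
\begin{equation}
\label{eq:vp}
v_p(\Delta')\ge\frac{2\sqrt2}3\cdot\frac{k^{3/2}}p-O\left(\frac{k^{3/2}}{p^2}+\frac{k^{1/2}(k-k_p)}p+k\right).
\end{equation}

\textbf{All primes.}
We multiply \eqref{eq:vp} by $\log p$ and sum over $p\le\sqrt k$. By the estimates of Mertens and Chebyshev,
$$\sum_{p\le\sqrt k}\frac{\log p}p=\left(\tfrac12-\delta\right)\log N+O(1),\qquad\sum_{p\le\sqrt k}\log p\ll\sqrt k.$$
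Moreover
$$\sum_p(k-k_p)\frac{\log p}p=\sum_{\nu=1}^k\sum_{p\mid w_\nu}\frac{\log p}p\ll k\log\log N.$$
Therefore
$$\log|\Delta'|\ge\tfrac{2\sqrt2}3k^{3/2}\left(\tfrac12-\delta\right)\log N-O(k^{3/2}\log\log N).$$
The lemma follows from \eqref{eq:theta} and \eqref{eq:gcd}.
\end{proof}

\subsection{Size of the determinant}

\begin{lemma}
\label{lem:upper}
If $\Delta\neq0$ then
$$\log|\Delta|\le\big(2-\theta(1-\delta)+o(1)\big)\Lambda.$$
\end{lemma}

\begin{proof}
Write $P(x)=cx^d\psi(1/x)$, where $\psi$ is a polynomial with $\psi(0)=1$. Fix $0<r\le1$ such that $\psi$ has no zero in
the disc $|u|\le r$, and let $\psi^{1/2}$ be the holomorphic square root with value $1$ at $0$.
Set $u_\nu=1/m_\nu$ and $v_\nu=1/n_\nu$. As $N$ is large and $z_\nu>0$,
$$z_\nu=|c|\sqrt\kappa\,(m_\nu n_\nu)^{d/2}\,\psi^{1/2}(u_\nu)\,\psi^{1/2}(v_\nu).$$
Let $R=dM+d$. For $f=x^iy^jP(x)^aP(y)^bz^l\in\cF$ we get
$$f(m_\nu,n_\nu,z_\nu)=(m_\nu n_\nu)^R\,G_f(u_\nu,v_\nu),$$
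where
$$G_f(u,v)=c^{a+b}(|c|\sqrt\kappa)^l\,u^{R-i-da-ld/2}\,v^{R-j-db-ld/2}\,\psi(u)^{a+l/2}\,\psi(v)^{b+l/2}.$$
Since $d$ is even, the exponents of $u$ and $v$ are non-negative \emph{integers}. So $G_f$ is holomorphic in a neighbourhood of
the polydisc $|u|,|v|\le r$. On this polydisc it is bounded by a number $H=e^{O(M)}$ independent of $f$.
By Cauchy's inequalities
$$G_f(u,v)=\sum_{\alpha,\beta\ge0}\gamma_{f,\alpha,\beta}\,u^\alpha v^\beta,\qquad|\gamma_{f,\alpha,\beta}|\le Hr^{-\alpha-\beta}.$$

Let $\xi=N^{\delta-1}/r$, so that $u_\nu,v_\nu\le r\xi$ and $\xi\le\frac12$. For a set $T$ of $k$ pairs $(\alpha,\beta)$, write
$\sigma(T)=\sum_{(\alpha,\beta)\in T}(\alpha+\beta)$. Then $\sigma(T)\ge A(k)$. The Cauchy--Binet formula gives
\begin{align*}
\big|\det G_f(u_\nu,v_\nu)\big|
 &\le\sum_T\big|\det(u_\nu^\alpha v_\nu^\beta)_{(\alpha,\beta)\in T}\big|\cdot\big|\det(\gamma_{f,\alpha,\beta})_{(\alpha,\beta)\in T}\big|\\
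 &\le(k!)^2H^k\sum_T\xi^{\sigma(T)}\\
 &\le(k!)^2H^k(2\xi)^{A(k)}\prod_{\alpha,\beta\ge0}\big(1+2^{-\alpha-\beta}\big).
\end{align*}
The last product is at most $e^4$. As $m_\nu n_\nu\le N^2$ and $A(k)\ll kM$, we find
$$\log|\Delta|\le2kR\log N-(1-\delta)A(k)\log N+O(kM+k\log k).$$
The error term is $o(\Lambda)$, and we conclude by \eqref{eq:theta}.
\end{proof}

\subsection{Comparison of the two bounds}

\begin{proof}[Proof of Lemma \ref{lem:aux}]
We have $\sqrt{1-\lambda^2/2}\ge1-\lambda^2/3$ and $\delta=\frac25\lambda^2$. Hence
\begin{align*}
2\lambda^2+\theta\left(\tfrac32-2\delta\right)
 &\ge2\lambda^2+2\left(1-\tfrac13\lambda^2\right)\left(1-\tfrac8{15}\lambda^2\right)\\
 &\ge2+\tfrac4{15}\lambda^2.
\end{align*}
So Lemmas \ref{lem:lower} and \ref{lem:upper} contradict each other for large $N$, unless $\Delta=0$.

This holds for every choice of $k$ points. The matrix of the values of $\cF$ at all the points
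$(m,n,\sqrt{\kappa P(m)P(n)})$, $(m,n)\in\cS$, therefore has rank less than $k$. (This is obvious if $\#\cS<k$.)
Thus a non-zero linear combination $U(x,y)+zV(x,y)$ of $\cF$ vanishes at all these points, and
$$U(x,y)^2-\kappa P(x)P(y)V(x,y)^2$$
vanishes on $\cS$. This polynomial has degree $O(M)$. It is not zero, because $P(x)P(y)$ is not a square in $\Cc(x,y)$.
\end{proof}

\begin{remark*}
For $\lambda=\delta=0$ the two bounds are both $\frac23\Lambda$, so the whole saving comes from \eqref{eq:gcd}.
For odd $d$ the functions $G_f$ involve $\sqrt{uv}$. Lemma \ref{lem:upper} is then weakened by
a fixed proportion of $\Lambda$, which \eqref{eq:gcd} does not make up.
\end{remark*}

\subsection{End of the count}
\label{sec:end}

\begin{proof}[Proof of Theorem \ref{th:pairs}]
\textbf{First case: $\kappa\le N^{1/2}$.}
By Theorem \ref{th:siegel} there are $O(N^{1-\delta})$ integers $n\le N$ with $n<N^{1-\delta}$ or $q(n)<N^{3/4}$.
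They belong to $O(N^{1-\delta+\epsilon})$ pairs of $\cP_\kappa$. For any other pair, \eqref{eq:core} gives
$$\gcd(P(m),P(n))\ge\sqrt{q(m)q(n)/\kappa}\ge N^{1/2},$$
so the pair is in $\cS$. By Lemmas \ref{lem:aux} and \ref{lem:curves} we have $\#\cS\ll N^{1-\delta+\epsilon}$.
It remains to note that $\eta<\delta$.

\textbf{Second case: $\kappa>N^{1/2}$.}
We may suppose that $\cP_\kappa$ is not empty, so that $\kappa\ll N^{2d}$.
For $(m,n)\in\cP_\kappa$ the integer $\kappa$ divides $q(m)q(n)$. Up to exchanging $m$ and $n$, we have
$u=\gcd(\kappa,q(n))\ge\sqrt\kappa>N^{1/4}$. There are $O(N^\epsilon)$ choices for the divisor $u$, then $O(N^{3/4+\epsilon})$ for $n$
by \eqref{eq:roots}, then $O(N^\epsilon)$ for $m$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Random signs along polynomial values}
\label{sec:clt}

We now suppose $c>0$. Let $I$ be the set of $n\in[1,N]$ with $P(n)>0$, so that $\#I=N-O(1)$.
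For $n\in I$ we have $g(P(n))=g(q(n))$, and for $u\ge1$ the expectation $\Ee\,g(u)$ is $1$ if $u$ is a square and $0$ otherwise.

The arguments of \cite{BWX} for $d\ge3$ use that $q(n)$ is usually of size close to $N^d$. We cannot prove this.
However Theorem \ref{th:pairs}, with $\kappa\neq1$, shows that $q(n)$ is usually a little larger than $N$, and this will be enough.

\begin{lemma}
\label{lem:core}
For $0<\tau<\eta/10$ let
$$b(\tau)=\limsup_{N\to\infty}\frac1N\#\{n\in I : q(n)\le N^{1+\tau}\}.$$
Then $b(\tau)\to0$ as $\tau\to0$.
\end{lemma}

\begin{proof}
Let $J$ be the set of primes in $[N^{2\tau},N^{\eta/4}]$.

\textbf{First case: $q(n)$ has no prime factor in $J$.}
We use Tur\'an's argument. Let $\omega_J(n)$ be the number of $p\in J$ dividing $P(n)$, and let
$L=\sum_{p\in J}\rho(p)/p$. By the prime ideal theorem, $L$ tends to $s\log\frac\eta{8\tau}$ as $N\to\infty$, where
$s\ge1$ is the number of irreducible factors of $P$. For $u\in J$, and for $u$ a product of two distinct primes of $J$,
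there are $N\rho(u)/u+O(1)$ integers $n\le N$ with $u\mid P(n)$. As $(\#J)^2\le N^{\eta/2}$, we obtain
$$\sum_{n\le N}(\omega_J(n)-L)^2\le NL+o(N).$$
So at most $N/L+o(N)$ integers $n\le N$ have $\omega_J(n)=0$. The number of $n\le N$ such that $p^2\mid P(n)$ for
some $p\in J$ is at most $\sum_{p\in J}d(N/p^2+1)=o(N)$. For all the other $n$, a prime of $J$ divides $q(n)$.
This case therefore concerns at most $N/L+o(N)$ integers.

\textbf{Second case: $q(n)\le N^{1+\tau}$ and a prime $p(n)\in J$ divides $q(n)$.}
The integer $q(n)/p(n)$ is at most $N^{1-\tau}$. If it takes the same value at $m\neq n$, then
$(m,n)\in\cP_\kappa$ for some $\kappa\le p(m)p(n)\le N^{\eta/2}$. By Theorem \ref{th:pairs} the number of $n$ in this case is at most
$$N^{1-\tau}+\sum_{\kappa\le N^{\eta/2}}R_\kappa(N)=o(N).$$

Hence $b(\tau)\le1/\log\frac\eta{8\tau}$.
\end{proof}

Fix $\tau$ as in Lemma \ref{lem:core}, small enough that $b(\tau)<\frac12$. Implied constants may now depend on $\tau$.
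Let $\cA$ be the set of $n\in I$ such that $q(n)>N^{1+\tau}$ and such that $q(m)\neq q(n)$ for all other $m\in I$.
As $R_1(N)=o(N)$,
\begin{equation}
\label{eq:A}
\#(I\setminus\cA)\le(b(\tau)+o(1))N.
\end{equation}
In the next lemma we sort solutions by their pairwise common divisors, as is done in \cite{CS} and \cite{BWX}.

\begin{lemma}
\label{lem:four}
There are $o(N^2)$ quadruples of pairwise distinct elements $n_1,n_2,n_3,n_4\in\cA$ such that
$q(n_1)q(n_2)q(n_3)q(n_4)$ is a square.
\end{lemma}

\begin{proof}
Write $q_i=q(n_i)$. The square-free integer $q_1$ divides $q_2q_3q_4$. Up to a permutation of $n_2,n_3,n_4$, we may suppose
$$e=\gcd(q_1,q_2)\ge q_1^{1/3}\ge N^{1/3}.$$
Let $\kappa=q_1q_2/e^2$. Both $(n_1,n_2)$ and $(n_3,n_4)$ belong to $\cP_\kappa$.

\textbf{First case: $\kappa\le N^\eta$.}
By Theorem \ref{th:pairs} the number of quadruples is at most $\sum_{\kappa\le N^\eta}R_\kappa(N)^2\ll N^{2-\eta}$.

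\textbf{Second case: $\kappa>N^\eta$.}
As $\kappa$ divides $q_3q_4$, up to exchanging $n_3$ and $n_4$ we have
$$u=\gcd(\kappa,q_3)\ge\sqrt\kappa\ge K,\qquad\text{where } K=\max\big(N^{\eta/2},N^{1+\tau}/e\big).$$
We choose in turn $n_1$, the divisor $e$ of $q_1$, the integer $n_2$ with $e\mid P(n_2)$, the divisor $u$ of $\kappa$, and the
integer $n_3$ with $u\mid P(n_3)$. Then $q_4$ is determined, and so is $n_4\in\cA$. There are $O(N^\epsilon)$ choices for each
divisor. For given $n_1$ and $e$, by \eqref{eq:roots} the number of choices for $(n_2,n_3)$ is
$$\ll N^\epsilon\left(\frac Ne+1\right)\left(\frac NK+1\right)\ll N^\epsilon\big(N^{1-\tau}+N^{2/3}+N^{1-\eta/2}\big).$$
The total is $O(N^{2-\tau+\epsilon})$.
\end{proof}

We finish with the martingale argument of Harper \cite{Ha}. It rests on the following case of McLeish's
theorem \cite[Corollary 2.13]{Mc}.

\begin{theorem}
\label{th:mcleish}
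For each $N$ let $(Z_{N,i})_i$ be a finite sequence of real martingale differences. Suppose that, as $N\to\infty$,
$$\sum_i\Ee Z_{N,i}^2\to1,\qquad\sum_i\Ee Z_{N,i}^4\to0,\qquad\limsup\sum_{i\neq j}\Ee Z_{N,i}^2Z_{N,j}^2\le1.$$
Then $\sum_iZ_{N,i}$ converges in law to the standard Gaussian.
\end{theorem}

\begin{lemma}
\label{lem:gauss}
The variable $T_N=(\#\cA)^{-1/2}\sum_{n\in\cA}g(q(n))$ converges in law to the standard Gaussian.
\end{lemma}

\begin{proof}
Let $\cA_p$ be the set of $n\in\cA$ such that $p$ is the largest prime factor of $q(n)$, and let
$$Z_p=(\#\cA)^{-1/2}\sum_{n\in\cA_p}g(q(n)).$$
Each $Z_p$ is $g(p)$ times a function of the values of $g$ at smaller primes. So the $Z_p$ are martingale differences,
with sum $T_N$. Since $q$ is injective on $\cA$, we have $\sum_p\Ee Z_p^2=1$.

If $\cA_p$ is not empty then the product of the primes up to $p$ exceeds $N$. Hence $p\gg\log N$ and
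$\#\cA_p\le d(N/p+1)=o(N)$, uniformly in $p$.

Suppose that $q(n_1)q(n_2)q(n_3)q(n_4)$ is a square, with all $n_i\in\cA$. If two of the $n_i$ are equal, then so are the
other two. Expanding the products, and using Lemma \ref{lem:four} and $\#\cA\gg N$, we get
\begin{align*}
\sum_p\Ee Z_p^4&\le\frac{3\sum_p(\#\cA_p)^2+o(N^2)}{(\#\cA)^2}=o(1),\\
\sum_{p\neq p'}\Ee Z_p^2Z_{p'}^2&\le\frac{\sum_{p\neq p'}\#\cA_p\,\#\cA_{p'}+o(N^2)}{(\#\cA)^2}\le1+o(1).
\end{align*}
Theorem \ref{th:mcleish} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:clt}]
By Theorem \ref{th:pairs} and \eqref{eq:A},
$$\Ee\Big(\sum_{n\in I\setminus\cA}g(q(n))\Big)^2\le\#(I\setminus\cA)+R_1(N)\le(b(\tau)+o(1))N.$$
Also $\Ee T_N^2=1$ and $0\le1-\sqrt{\#\cA/N}\le b(\tau)+o(1)$. So the $L^2$ norm of $S_N/\sqrt N-T_N$ is at most
$2\sqrt{b(\tau)}+o(1)$. For real $t$, Lemma \ref{lem:gauss} gives
$$\limsup_{N\to\infty}\Big|\Ee\exp\big(itS_N/\sqrt N\big)-\exp(-t^2/2)\Big|\le2|t|\sqrt{b(\tau)}.$$
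The left side does not depend on $\tau$, so it is zero by Lemma \ref{lem:core}. L\'evy's continuity theorem ends the proof.
\end{proof}

Although Theorem \ref{th:clt} leaves out odd degrees, it covers pair correlations in every degree.

\begin{example}
Let $Q\in\Zz[x]$ have any degree at least $2$, no multiple root and a positive leading coefficient. Let $h$ be an integer
that is not a difference of two roots of $Q$ (in particular $h\neq0$). Then $P(x)=Q(x)Q(x+h)$ has even degree and simple roots. Hence
$$\frac1{\sqrt N}\sum_{1\le n\le N}g(Q(n))\,g(Q(n+h))$$
converges in law to the standard Gaussian.
\end{example}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
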